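\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\II}{\mathcal I}
\newcommand{\VV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Psef}{Psef}
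\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The cone conjecture under specialization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Morrison--Kawamata conjecture on the nef cone passes from the generic fiber of a smooth family of Calabi--Yau varieties to every special fiber with the same Picard number. This holds in every dimension, in equal and in mixed characteristic, and extends to Calabi--Yau pairs with strongly $F$-regular special fiber. The proof uses neither flips, nor abundance, nor resolution of singularities in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The nef cone of a Calabi--Yau variety can have infinitely many walls, and its automorphism group can be infinite. The cone conjecture of Morrison \cite{Mor} and Kawamata \cite{Kaw97}, extended to pairs by Totaro \cite{Tot}, says that the second fact accounts for the first: the group should act on the cone with a rational polyhedral fundamental domain.

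Over the complex numbers the conjecture is known for surfaces \cite{Ste,Nam,Tot}, for hyperk\"ahler manifolds \cite{AV} and their quotients \cite{PS,Gac}, and for several families of Calabi--Yau manifolds. Most proofs depend on a Torelli theorem, and much less is known in characteristic $p>0$. Lieblich--Maulik \cite{LM} treated $K3$ surfaces for odd $p$, and Wang \cite{Wan} deduced the case of Enriques surfaces for odd $p$. Enriques surfaces in characteristic $2$ were settled only recently, by Brandhorst--Martin--Schnieders \cite{BMS}.

One would like to deduce such results from the generic case by specialization. The difficulty was already observed by Barth--Peters \cite{BP}. On a special fiber new curves appear and the nef cone shrinks, but automorphisms of the generic fiber are lost as well. Two questions present themselves:
\begin{itemize}
\item Do enough automorphisms survive to give a polyhedral fundamental domain on the smaller cone?
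\item In how many ways can a given variety specialize?
\end{itemize}
For a large class of complex Enriques surfaces, Brandhorst--Shimada \cite{BS} computed exactly how the volume of the fundamental domain changes. Lutz \cite{Lut} proved that Morrison's conjecture is a deformation invariant of smooth complex Calabi--Yau threefolds. Li--Zhao \cite{LZ} compared the conjecture for a fibration in characteristic $0$ with the conjecture for its generic fiber, by means of the minimal model program; see also \cite{GLSW}. These methods are not available in positive or mixed characteristic in higher dimension. There, even the cone theorem for fourfold pairs is the subject of current work \cite{Wal}.

Our main result (Theorem~\ref{thm:smooth}) answers the first question affirmatively in all dimensions and all characteristics, whenever the generic fiber satisfies the conjecture and the Picard number does not jump. It follows from a finiteness theorem for chambers (Theorem~\ref{thm:chambers}), which also shows that the answer to the second question is ``finitely many'' (Corollary~\ref{cor:models}).

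The new idea is to compare all models at once through the linear series that they cut out on the special fiber. The asymptotic orders of vanishing of these series are convex functions, and a change of model changes them only by linear functions. We show that they are semicontinuous uniformly in the valuation, up to the boundary of the pseudo-effective cone. This takes the place of the termination of flips.

\subsection{Definition of Calabi--Yau families}
For a projective variety $Y$ over a field, let $N^1(Y)$ be the lattice of numerical classes of line bundles, $\rho(Y)$ its rank, and $\Amp(Y)\subset \Psef(Y)$ the ample cone and the closed pseudo-effective cone. For an open convex cone $C\subset N^1(Y)\otimes\R$, let $C^+$ be the convex hull of the rational points of $\overline C$. We write $\aut(Y,\Delta)$ for the image of $\Aut(Y,\Delta)$ in $\mathrm{GL}(N^1(Y))$.

We say that $(Y,\Delta)$ \emph{satisfies the cone conjecture} if $\aut(Y,\Delta)$ has a rational polyhedral fundamental domain on $\Amp(Y)^+$. This is Morrison's form of the conjecture. \emph{Kawamata's form} requires in addition that $\Amp(Y)^+$ be the cone of effective nef classes.

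\begin{definition}
A \emph{Calabi--Yau pair} over an algebraically closed field of characteristic $p$ is a normal projective variety $X$ with an effective $\Q$-divisor $\Delta$ such that $K_X+\Delta$ is $\Q$-Cartier and numerically trivial, and such that $(X,\Delta)$ is klt if $p=0$ and strongly $F$-regular if $p>0$.
\end{definition}

Let $R$ be an excellent discrete valuation ring with fraction field $K$. Let $\XX$ be a normal, flat and projective $R$-scheme with geometrically integral fibers of dimension $n$, and let $\Delta$ be an effective horizontal $\Q$-divisor. We denote the generic fiber by $(Y,\Delta_Y)$, the special fiber by $\XX_0$, and the geometric special fiber by $(X,\Delta_X)$.

\begin{definition}\label{def:family}
We call $(\XX,\Delta)$ a \emph{Calabi--Yau family} if it is of one of the following types.
\begin{enumerate}[(a)]
\item $\XX$ is smooth over $R$, $\Delta=0$, and $K_Y\equiv 0$.
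\item $K_\XX+\Delta\sim_\Q0$, the pair $(\XX,\XX_0+\Delta)$ is plt, $(X,\Delta_X)$ is a Calabi--Yau pair, and there is an integer $r>0$ such that the $r$th power of every line bundle on $Y$ extends to a line bundle on $\XX$.
\end{enumerate}
\end{definition}

The plt condition in (b) follows from the others by inversion of adjunction (see \cite{MSTWW} for mixed characteristic), but we do not use this.

\subsection{Chambers}\label{subsec:chambers}
Fix a Calabi--Yau family $(\XX,\Delta)$. In type (a), a \emph{model} is any family $\XX'$ of type (a) together with a birational map $\XX'\dashrightarrow\XX$ over $R$. In type (b), a \emph{model} is a copy $\XX'$ of $\XX$ together with the birational map induced by an element of $\Aut(Y,\Delta_Y)$. Two models are regarded as equal if the birational map between them is an isomorphism.

By Lemma~\ref{lem:models} below, there is a sublattice $\Lambda\subset N^1(Y)$ of finite index whose classes extend to line bundles on all models. We put $\Lambda_\R:=\Lambda\otimes\R$. The \emph{chamber} of a model $\XX'$ is the open cone
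\[
\Amp(\XX')\subset \Lambda_\R
\]
of classes that are ample on its geometric special fiber. Its closure is denoted by $\Nef(\XX')$. The chambers lie in $\Psef(Y)$, and distinct models have disjoint chambers. We make no assumption on their union.

\subsection{Main results}
Our first main result is as follows.

\begin{theorem}\label{thm:smooth}
Let $Y$ and $X$ be connected geometric fibers of a smooth projective morphism to a Noetherian scheme, with $X$ a specialization of $Y$. Suppose that $K_Y\equiv0$ and $\rho(X)=\rho(Y)$. If $Y$ satisfies the cone conjecture, then so does $X$, and a subgroup of finite index in $\aut(X)$ comes from $\aut(Y)$. The same holds for Kawamata's form of the conjecture.
\end{theorem}

If $Y$ is in characteristic $0$ and $H^2(Y,\OO_Y)=0$, then $\rho(Y)=b_2(Y)=b_2(X)\ge\rho(X)$, so the condition on Picard numbers is automatic. Thus the conjecture for the generic member of a family of Calabi--Yau manifolds implies the conjecture for all of its smooth projective specializations, in every characteristic. Theorem~\ref{thm:smooth} is deduced from the following more general statement.

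\begin{theorem}\label{thm:pairs}
Let $(\XX,\Delta)$ be a Calabi--Yau family whose generic fiber $(Y,\Delta_Y)$ satisfies the cone conjecture over $K$. Let $\aut(\XX,\Delta)$ be the image in $\mathrm{GL}(\Lambda_\R)$ of the group of automorphisms of $(\XX,\Delta)$ over $R$.
\begin{enumerate}[{\rm(1)}]
\item The group $\aut(\XX,\Delta)$ has a rational polyhedral fundamental domain on $\Amp(\XX)^+$.
\item If $\rho(X)=\rho(Y)$, then $(X,\Delta_X)$ satisfies the cone conjecture, and $\aut(\XX,\Delta)$ has finite index in $\aut(X,\Delta_X)$.
\end{enumerate}
\end{theorem}

Our second main result does not assume the cone conjecture.

\begin{theorem}\label{thm:chambers}
Let $(\XX,\Delta)$ be a Calabi--Yau family, and let $\Pi\subset\Psef(Y)$ be a rational polyhedral cone.
\begin{enumerate}[{\rm(1)}]
\item For every model $\XX'$, the cone $\Pi\cap\Nef(\XX')$ is rational polyhedral.
\item Only finitely many chambers meet $\Pi$.
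\end{enumerate}
\end{theorem}

For effective divisors in characteristic $0$, statements of this kind are due to Shokurov \cite{Sho} and Birkar--Cascini--Hacon--McKernan \cite{BCHM}, and are proved by running the minimal model program. In Theorem~\ref{thm:chambers} the generators of $\Pi$ need be neither big nor effective.

\begin{corollary}\label{cor:models}
Let $Y$ be a smooth projective geometrically connected variety over $K$ with $K_Y\equiv0$ that satisfies the cone conjecture. Up to isomorphism, there are only finitely many smooth projective $R$-schemes with generic fiber $Y$.
\end{corollary}

\begin{corollary}\label{cor:movable}
Let $X$ be a smooth projective variety with $K_X\equiv0$ over an algebraically closed field of any characteristic. Suppose that the interior of its movable cone is covered by the $\Bir(X)$-translates of a rational polyhedral cone in $\Psef(X)$. Then the smooth projective varieties $X'$ birational to $X$ with $K_{X'}\equiv 0$ are finite in number up to isomorphism, and each satisfies the cone conjecture.
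\end{corollary}

\begin{remark}
We do not prove the cone conjecture for all complex Calabi--Yau manifolds. If the Picard number jumps, as it does for a supersingular reduction of a $K3$ surface, Theorem~\ref{thm:pairs} concerns only the part of the nef cone that comes from the generic fiber.
\end{remark}

\subsection{The plan of the paper}
Section~\ref{sec:val} collects estimates for valuations and Frobenius splittings on one Calabi--Yau pair. In Section~\ref{sec:orders} we compare models and prove the uniform semicontinuity. In Section~\ref{sec:curves} we construct curves of bounded length. The main theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:examples} lists unconditional cases of the conjecture and returns to the volume of the fundamental domain.

\section{Valuations, test ideals and Frobenius splittings}\label{sec:val}
In this section $(X,\Delta)$ is a Calabi--Yau pair of dimension $n$. A \emph{valuation} is a positive multiple $v$ of the order of vanishing along a prime divisor over $X$. Its log discrepancy with respect to $(X,\Delta)$ is denoted by $A(v)$, and is homogeneous in $v$.

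If $G$ is an effective $\Q$-Cartier divisor, then $(X,\Delta+\varepsilon G)$ is klt for small $\varepsilon>0$. For $p>0$ this holds because strong $F$-regularity survives small perturbations and implies klt \cite{HW}. Hence there is a constant $C_G$ with
\begin{equation}\label{eq:klt}
v(G)\le C_G\,A(v)\qquad\text{for all }v.
\end{equation}

\subsection{Projection to $\PP^n$}
We fix a finite, separable and surjective morphism $\pi\colon X\to P:=\PP^n$. Let $\bar v$ be the restriction of $v$ to the function field of $P$, and let $A_P$ be the log discrepancy on $P$. If $G$ is an effective Cartier divisor on $X$, then $\pi_*G$ is locally defined by the norm of an equation of $G$. Therefore, for a valuation $u$ on $P$,
\begin{equation}\label{eq:norm}
u(\pi_*G)=\sum_{\bar w=u}d_w\,w(G),
\end{equation}
where the local degrees $d_w$ are positive integers with sum $\deg\pi$.

\begin{lemma}\label{lem:projection}
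There is a constant $C_0$ with the following properties.
\begin{enumerate}[{\rm(1)}]
\item $A_P(\bar v)\le C_0A(v)$ for all $v$.
\item $A(w)\le C_0$ whenever $\bar w=\ord_y$ for a closed point $y\in P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_0$ be the sum of $\Delta$ and the ramification divisor of $\pi$. It is effective and $\Q$-Cartier. Let $F$ be a divisor over $X$ lying above a divisor $E$ over $P$, with ramification index $e$ and different exponent $\mathfrak d\ge e-1$. The Hurwitz formula gives
\[
A(\ord_F)+\ord_F(G_0)=e\,(A_P(\ord_E)-1)+\mathfrak d+1\ \ge\ e\,A_P(\ord_E).
\]
Together with \eqref{eq:klt}, this proves (1).

Cover $P$ by finitely many affine open sets. On each, choose sections of $\pi_*\OO_X$ that form a basis at the generic point, and let $c_0\neq0$ be their discriminant. If $\ord_E=\ord_y$, then $\mathfrak d\le\ord_y(c_0)$, which is bounded independently of $y$. Since $A_P(\ord_y)=n$, the displayed equality proves (2).
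\end{proof}

\subsection{Test ideals}\label{subsec:test}
Let $\fa_\bullet=(\fa_l)$ be a graded sequence of non-zero ideals on $P$, indexed by the sufficiently divisible integers $l$, such that $\fa_l$ is generated by forms of degree at most $bl$. Put $u(\fa_\bullet):=\lim u(\fa_l)/l$. For an integer $m>0$, let $\tau_m(\fa_\bullet)$ be the multiplier ideal (if $p=0$) or the test ideal (if $p>0$) of $\fa_l^{m/l}$, for $l$ sufficiently divisible. It is monotone in $\fa_\bullet$, and it has two standard properties:
\begin{enumerate}[(T1)]
\item $m\,u(\fa_\bullet)-A_P(u)\le u(\tau_m(\fa_\bullet))\le m\,u(\fa_\bullet)$ for every valuation $u$ on $P$;
\item $\tau_m(\fa_\bullet)\otimes\OO_P(\lceil mb\rceil+1)$ is globally generated.
\end{enumerate}
For $p=0$ these follow from the definition, subadditivity and Nadel vanishing \cite[Chapter~9]{Laz}. For $p>0$, the first inequality in (T1) is the inclusion of test ideals in multiplier ideals \cite{HY}. Moreover, by \cite{BlMS}, the test ideal of $\fa^\lambda$ is the smallest ideal $\tau$ with $\fa^{\lceil\lambda q\rceil}\subset\tau^{[q]}$, for every large power $q$ of $p$. This gives the second inequality in (T1), and it gives (T2).

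\subsection{Frobenius splittings}
Suppose that $p>0$, and write $q=p^e$. We put
\begin{equation}\label{eq:Ce}
\CC_e:=\mathcal Hom\bigl(F^e_*\OO_X(\lceil(q-1)\Delta\rceil),\OO_X\bigr)\cong F^e_*\OO_X\bigl(\lfloor(1-q)(K_X+\Delta)\rfloor\bigr).
\end{equation}
The composite of a section of $\CC_e$ with a section of $\CC_{e'}$ is a section of $\CC_{e+e'}$. Strong $F$-regularity says that every non-zero function on an affine open set is sent to $1$ by a section of some $\CC_e$.

\begin{lemma}\label{lem:split}
There are a number $\delta>0$ and, for each closed point $x\in X$, a finite set $\VV_x$ of valuations with the following property. Let $G$ be an effective Cartier divisor with equation $f$ at $x$, and let $l>0$ be an integer such that
\[
v(G)\le\delta\, l\,A(v)\qquad\text{for all }v\in\VV_x.
\]
Then, for every large $e$, there is $\varphi\in\CC_{e,x}$ with $\varphi(f^{\lceil q/l\rceil})=1$. If $X$ is smooth and $\Delta=0$, we can take $\delta=1/(2n)$.
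\end{lemma}

\begin{proof}
At a smooth point, a function of order less than $q$ belongs to a basis of $F^e_*\OO$. This proves the last assertion, with $\VV_x=\{\ord_x\}$.

In general, let $\operatorname{Spec}S$ be one of the affine sets used in Lemma~\ref{lem:projection}, and let $\operatorname{Spec}T$ be its preimage. By \cite[Lemmas~6.4 and~6.5]{HH}, the discriminant $c_0$ satisfies
\[
c_0\,T^{1/q}\subset S^{1/q}\otimes_ST\qquad\text{for all }q.
\]
Choose a non-zero $c_1\in S$ vanishing on $\pi(\operatorname{Supp}\Delta)$, and put $c:=c_0c_1$. Choose $e_0$ and a section $\varphi_0$ of $\CC_{e_0}$ with $\varphi_0(c)=1$. We take $\delta$ so small that $\delta C_0\deg\pi\le1/(2p^{e_0})$ for each of the finitely many affine sets.

Let $y:=\pi(x)$, and let $\VV_x$ consist of the extensions of $\ord_y$. Let $g$ be an equation of $\pi_*G$ at $y$; it is a multiple of $f$ at $x$. By \eqref{eq:norm} and Lemma~\ref{lem:projection}(2), we have $\ord_y(g)\le l/(2p^{e_0})$. Put $q':=q/p^{e_0}$ and $h:=g^{\lceil q/l\rceil}$. For large $e$ we have $\ord_y(h)<q'$, so there is an $S_y$-linear map $\psi\colon S_y^{1/q'}\to S_y$ with $\psi(h^{1/q'})=1$.

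The map $z\mapsto(\psi\otimes1)(c\,z^{1/q'})$ sends $h$ to $c$. Thanks to the factor $c_1$, it is a section of $\CC_{e-e_0}$. Its composite with $\varphi_0$ sends $h$ to $1$. We obtain $\varphi$ by first multiplying by $h/f^{\lceil q/l\rceil}$.
\end{proof}

\section{Orders of vanishing on the special fiber}\label{sec:orders}
From now on $(\XX,\Delta)$ is a Calabi--Yau family.

\subsection{Comparison of models}

\begin{lemma}\label{lem:models}
Any two models are isomorphic in codimension one, and the induced birational map between their geometric special fibers preserves log discrepancies. There is a sublattice $\Lambda\subset N^1(Y)$ of finite index whose classes extend to line bundles on every model, and which injects into $N^1$ of every geometric special fiber. Distinct models have disjoint chambers.
\end{lemma}

\begin{proof}
Consider type (a). A birational map between smooth projective varieties with numerically trivial canonical class preserves log discrepancies, is an isomorphism in codimension one, and preserves numerical equivalence of divisors. All three facts follow from the negativity lemma on the normalized graph; compare \cite[Theorem~3.52]{KM}. They apply to the generic fibers.

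For the special fibers we argue as Matsusaka--Mumford \cite{MM}. If the special fiber of one model were exceptional over the other, which is regular, then it would be ruled by Abhyankar's theorem \cite[VI.1.2]{Kol96}. This is impossible, since it is smooth with numerically trivial canonical class. Hence the map is an isomorphism at the generic points of the special fibers, and the three facts apply to the geometric special fibers too. We take $\Lambda=N^1(Y)$.

Consider type (b). Let $\omega$ be a relative pluricanonical form that trivializes a multiple of $K_\XX+\Delta$, and let $\varpi$ be a uniformizer of $R$. An element $g\in\Aut(Y,\Delta_Y)$ multiplies $\omega$ by a scalar in $K^\times$. The log discrepancy $a(E)$ of a divisor $E$ over $(\XX,\XX_0+\Delta)$ is determined by the orders of $\omega$ and $\varpi$ along $E$. It follows that
\[
a(gE)=a(E)+c_g\ord_E(\varpi),\qquad c_{g^{-1}}=-c_g,
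\]
with $c_g$ independent of $E$. Since the pair is plt, we have $a(E)\ge0$, with equality only for $E=\XX_0$. Taking $E=\XX_0$ for both $g$ and $g^{-1}$, we get $c_g=0$ and $g\XX_0=\XX_0$. Thus $g$ induces a birational automorphism of $X$ that preserves $\omega|_X$ up to a scalar, and so preserves log discrepancies. We take $\Lambda=rN^1(Y)$.

In both types, a line bundle $B$ on a model is numerically trivial on one fiber if and only if it is so on the other. Indeed, this is detected by the numbers $B\cdot H^{n-1}$ and $B^2\cdot H^{n-2}$ for an ample $H$. Finally, if $B$ is ample on two models, then both are $\operatorname{Proj}$ of the section ring of $B$, and they are equal.
\end{proof}

Thus the set of valuations $v$ on the geometric special fiber, and the function $A(v)$, are common to all models.

\subsection{The functions $\sigma_v$}
Let $\XX'$ be a model with geometric special fiber $X'$. For a line bundle $B$ on $\XX'$, the \emph{restricted system} of $B$ is the linear system on $X'$ spanned by the restrictions of $H^0(\XX',B)$. Let $\fb(B)$ be its base ideal. If $B$ has a non-zero section on the generic fiber, then $\fb(B)\ne0$, because we can multiply the section by a suitable power of the uniformizer. For $B$ big on the generic fiber, we put
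\[
\sigma_v(B;\XX'):=\lim_{l\to\infty}v(\fb(lB))/l.
\]

This function is non-negative, homogeneous and subadditive, and it vanishes on line bundles that are ample on $\XX'$. It depends only on the numerical class of $B$. To see this, write $B\sim_\Q H+E$ with $H$ ample on $\XX'$ and $E$ effective and horizontal. If $B_0\equiv0$, then $\varepsilon H+B_0$ is ample for every $\varepsilon>0$, so
\[
\sigma_v(B+B_0;\XX')\le(1-\varepsilon)\,\sigma_v(B;\XX')+\varepsilon\, v(E|_{X'}).
\]
Hence $\sigma_v(\,\cdot\,;\XX')$ extends to a continuous convex function on the interior of $\Psef(Y)$. We extend it to the boundary by taking limits along segments from the interior. The result is lower semicontinuous, homogeneous and subadditive, and it vanishes on $\Nef(\XX')$. In particular it does not increase when a class in $\Nef(\XX')$ is added. We put
\[
s(B;\XX'):=\sup_v\frac{\sigma_v(B;\XX')}{A(v)}.
\]

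\begin{lemma}\label{lem:linear}
For two models $\XX'$, $\XX''$ and a valuation $v$, there is a linear form $\lambda$ on $\Lambda_\R$ such that $\sigma_v(\,\cdot\,;\XX'')=\sigma_v(\,\cdot\,;\XX')+\lambda$ on $\Psef(Y)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:models}, a line bundle $B$ that extends to both models has the same sections on both. For a section $t$ that does not vanish on the special fiber, consider the number $v(t|_{X''})-v(t|_{X'})$. It does not depend on $t$, since the quotient of two sections restricts to the same rational function on $X'$ and $X''$. It is additive in $B$, and it equals the difference of the orders of the two base ideals. The lemma follows by passing to the limit.
\end{proof}

\subsection{Uniform semicontinuity}
The next proof combines two known devices. One is the approximation of orders of vanishing by multiplier ideals, with error at most the log discrepancy \cite{BFJ,JM}. The other is the stabilization of these ideals at the boundary of the pseudo-effective cone, due to Hacon \cite{Hac} and, for $p>0$, to Musta\c t\u a \cite{Mus}.

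\begin{proposition}\label{prop:semicont}
Fix a model $\XX'$ and a class $B\in\Psef(Y)$. Then $s(B;\XX')<\infty$. For every $\varepsilon>0$ there is a neighborhood $U$ of $B$ such that
\[
\sigma_v(B';\XX')\ge\sigma_v(B;\XX')-\varepsilon A(v)
\]
for all $B'\in U\cap\Psef(Y)$ and all valuations $v$.
\end{proposition}

\begin{proof}
We omit $\XX'$ from the notation and apply Section~\ref{sec:val} to its geometric special fiber. Choose $\Q$-line bundles $B_i$ with classes converging to $B$, such that $B_i-B$ and $B_i-B_{i+1}$ lie in $\Amp(\XX')$. For each $v$, the sequence $\sigma_v(B_i)$ increases to $\sigma_v(B)$.

Let $\fa_{i,l}$ be the ideal on $P$ generated by the equations of $\pi_*G$, where $G$ runs through the restricted system of $lB_i$. These ideals form a graded sequence for each $i$. They are generated in degree at most $bl$, with $b$ independent of $i$. Applying \eqref{eq:norm} to a general $G$, we obtain
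\begin{equation}\label{eq:sum}
u(\fa_{i,\bullet})=\sum_{\bar w=u}d_w\,\sigma_w(B_i).
\end{equation}
For divisible $l$, the restricted system of $l(B_i-B_{i+1})$ has a member avoiding any given fiber of $\pi$. Hence $\fa_{i+1,l}\subset\fa_{i,l}$.

Fix $m$. The ideals $\tau_m(\fa_{i,\bullet})$ decrease with $i$. By (T2) they are determined by subspaces of one finite-dimensional vector space, so they are constant from some index $i_0$ on. By (T1),
\[
u(\fa_{i,\bullet})-u(\fa_{i_0,\bullet})\le A_P(u)/m\qquad(i\ge i_0).
\]
Each term of the sum \eqref{eq:sum} increases with $i$, so the same bound holds for each term. Letting $i\to\infty$ and using Lemma~\ref{lem:projection}(1), we get
\[
\sigma_v(B)\le\sigma_v(B_{i_0})+C_0A(v)/m\qquad\text{for all }v.
\]
We have $s(B_{i_0})<\infty$ by \eqref{eq:klt}, and hence $s(B)<\infty$. If $B'$ is close to $B$, then $B_{i_0}-B'$ is ample, so $\sigma_v(B_{i_0})\le\sigma_v(B')$. It remains to take $m\ge C_0/\varepsilon$.
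\end{proof}

\section{Curves of bounded length}\label{sec:curves}
We need a bound on the length of curves in terms of the invariant $s$. In positive characteristic, the proof uses the method of Cascini--Tanaka--Xu \cite{CTX} of multiplying by sections for as long as a Frobenius map stays non-zero, followed by Schwede's $F$-adjunction \cite{Sch} and bend-and-break.

\begin{proposition}\label{prop:length}
There is a constant $\kappa>0$ such that the following holds for every model $\XX'$. Let $M\in\Nef(\XX')\setminus\Amp(\XX')$, $D\in\Psef(Y)$ and $c>0$. Suppose that $s(D;\XX')\le c$ and that $tM-D\in\Amp(\XX')$ for some $t>0$. Then the geometric special fiber of $\XX'$ contains a curve $\ell$ with
\[
M\cdot\ell=0,\qquad 0<-D\cdot\ell\le\kappa c.
\]
\end{proposition}

\begin{proof}
Write $(X,\Delta)$ for the geometric special fiber of $\XX'$. Let $\delta$ be as in Lemma~\ref{lem:split} if $p>0$, and put $\delta=1$ if $p=0$. It can be chosen independently of the model: the fibers are smooth in type (a), and mutually isomorphic in type (b). We put $\kappa:=6n/\delta$.

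After rescaling $D$ and $M$, we may assume that $c=\delta/2$ and that $L:=M-D$ is ample. We must find a curve $\ell$ with $M\cdot\ell=0$ and $L\cdot\ell\le3n$. Choose $L'\in\Amp(\XX')$ such that $L/4-L'$ is ample and $D':=D+L'$ is rational. Then $D'$ is big and $s(D';\XX')\le\delta/2$.

Suppose that $p=0$. The log canonical threshold of the graded sequence $\fb(lD')$ equals $1/s(D';\XX')\ge2$ \cite{JM,BJ}. So, for large divisible $l$, a general member $G$ of the restricted system of $lD'$ gives a klt pair $(X,\Delta+G/l)$. Since $M-(K_X+\Delta+G/l)\equiv L-L'$ is ample, the cone theorem with Kawamata's bound \cite[Theorem~3.7]{KM} gives a curve $\ell$ with $M\cdot\ell=0$ and $(L-L')\cdot\ell\le2n$. Then $L\cdot\ell\le3n$.

From now on $p>0$.

\emph{Step 1: the subvariety.} By \cite{Bir}, the augmented base locus of the nef class $M$ on $X$ is the union of the subvarieties on which $M$ is not big. It is non-empty. Let $V$ be an irreducible component, of dimension $d\ge1$; then $M^d\cdot V=0$. By the definition of the augmented base locus, there are an integer $m>0$ and a line bundle $Q$ on $X$ such that $mM-Q$ is ample and $V$ is a component of the base locus of $|Q|$.

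Let $\fp$ be the maximal ideal of $\OO_{X,V}$, and let $\mu$ be its number of generators. Choose $a$ such that the base ideal of $|Q|$ in $\OO_{X,V}$ contains $\fp^a$. The divisorial sheaves in \eqref{eq:Ce} are finite in number up to numerically trivial twists. By Fujita's vanishing theorem, there is an ample line bundle $H$ such that all of them, and also $\II_V$, become globally generated after twisting by $H$.

\emph{Step 2: adjunction.} Pick $x\in V$. For large divisible $l$, a general member $G$ of the restricted system of $lD'$ satisfies the hypothesis of Lemma~\ref{lem:split} at $x$. Let $q=p^e$ be large. By the choice of $H$, the stalk $\CC_{e,x}$ is generated over $F^e_*\OO_{X,x}$ by global maps $F^e_*\OO_X(-H)\to\OO_X$. Hence one of these maps, say $\varphi$, has the following property for $Z=\lceil q/l\rceil G$:
\begin{equation}\label{eq:active}
\varphi\bigl(F^e_*\OO_X(-H-Z)\bigr)\not\subset\II_V.
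\end{equation}
This property can be tested at the generic point of $V$.

Add members of $|Q|$ to $Z$, one at a time, for as long as \eqref{eq:active} can be preserved. Fewer than $\mu q$ members are added, because $\fp^{\mu q}\subset\fp^{[q]}$. Then add members of $|H|$ containing $V$ in the same way. Fewer than $a$ of these are added, because $\fp^a$ lies in the base ideal of $|Q|$. The final divisor $Z$ satisfies \eqref{eq:active} and
\[
\varphi\bigl(F^e_*\II_V(-H-Z)\bigr)\subset\II_V.
\]
So $\varphi$ induces a non-zero map $F^e_*\OO_V(-H-Z)\to\OO_V$. Such a map extends to the normalization $\widetilde V$ of $V$ \cite{Sch,BlS}. By duality for Frobenius, $(1-q)K_{\widetilde V}+(H+Z)|_{\widetilde V}$ is linearly equivalent to an effective divisor.

Let $\Theta$ be a product of $d-1$ ample classes on $\widetilde V$. We have $Q\cdot\Theta\le mM\cdot\Theta$ and $G/l\equiv M-(L-L')$. Intersecting with $\Theta$, dividing by $q$ and letting $q\to\infty$, we obtain
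\begin{equation}\label{eq:adjunction}
-K_{\widetilde V}\cdot\Theta\ \ge\ \tfrac34\,L\cdot\Theta-(\mu m+1)\,M\cdot\Theta.
\end{equation}

\emph{Step 3: bend-and-break.} Since $M^d\cdot V=0$, the ratio $(M\cdot\Theta)/(L\cdot\Theta)$ tends to $0$ for $\Theta=(L+tM)^{d-1}$ as $t\to\infty$. Approximating these classes by rational ones, we find smooth complete intersection curves $C$ in the smooth locus of $\widetilde V$ with $(M\cdot C)/(L\cdot C)$ arbitrarily small. By \eqref{eq:adjunction} we may assume $-K_{\widetilde V}\cdot C>0$.

Fix $b>0$. The theorem of Miyaoka--Mori \cite[II.5.8]{Kol96} gives a rational curve $\ell_b$ with
\[
(L+bM)\cdot\ell_b\le2d\,\frac{(L+bM)\cdot C}{-K_{\widetilde V}\cdot C}.
\]
By \eqref{eq:adjunction}, the right-hand side is at most $3n$ for suitable $C$. Curves on $X$ of $L$-degree at most $3n$ lie in finitely many numerical classes. Hence $M\cdot\ell_b=0$ for large $b$.
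\end{proof}

\begin{corollary}\label{cor:nef}
Let $\XX'$ be a model.
\begin{enumerate}[{\rm(1)}]
\item If $N\in\Lambda\cap\Psef(Y)$ and $s(N;\XX')<1/\kappa$, then $N\in\Nef(\XX')$.
\item Let $N\in\Lambda\cap\Nef(\XX')$, $B\in\Psef(Y)$ and $c>0$, with $s(B;\XX')\le c$. If $B+tN\in\Nef(\XX')$ for some $t\ge0$, then $B+\kappa cN\in\Nef(\XX')$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $H\in\Amp(\XX')$.

(1) If $N$ is not nef, then $M=H+tN$ is nef and not ample for some $t>0$. Proposition~\ref{prop:length} with $D=N$ gives a curve with $0<-N\cdot\ell<1$. But $N\cdot\ell$ is an integer.

(2) Let $t_0$ be the infimum of the numbers $t\ge0$ for which $B+H+tN$ is ample. Suppose that $t_0>0$, and put $D=B+H$ and $M=D+t_0N$. Then $M$ is nef and not ample, and $2M-D$ is ample. Proposition~\ref{prop:length} gives a curve with $0<t_0\,N\cdot\ell\le\kappa c$. Since $N\cdot\ell$ is an integer, $t_0\le\kappa c$. Now let $H$ tend to $0$.
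\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}
Let $\Pi\subset\Psef(Y)$ be a rational polyhedral cone, and fix a norm on $\Lambda_\R$. In proving Theorem~\ref{thm:chambers} we are free to enlarge $\Pi$, so we assume that it has non-empty interior. For a fixed model, $s$ is bounded on bounded subsets of $\Pi$, by Proposition~\ref{prop:semicont} and subadditivity.

\subsection{The walls of one chamber}
We prove Theorem~\ref{thm:chambers}(1). We may assume that $\Pi$ meets $\Amp(\XX')$. Let $N_1,\dots,N_k\in\Lambda$ generate $\Pi$, and choose $c>0$ with $s(N_i;\XX')\le c$ for all $i$. Let $\mathcal L$ be the set of integral linear forms $\lambda$ on $\Lambda$ that are non-negative on $\Nef(\XX')$ and satisfy $\lambda(N_i)\ge-\kappa c$ for all $i$. We put
\[
\Pi':=\{B\in\Pi\mid\lambda(B)\ge0\text{ for all }\lambda\in\mathcal L\}\ \supset\ \Pi\cap\Nef(\XX').
\]
The integer vectors $(\lambda(N_i))_i$ are bounded below. By Dickson's lemma, only finitely many of them are minimal for the componentwise order. These suffice to define $\Pi'$, which is therefore rational polyhedral.

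Suppose that $\Pi'\ne\Pi\cap\Nef(\XX')$. Then the interior of $\Pi'$ meets the boundary of $\Nef(\XX')$. So it contains a boundary point $M$ at which $\Nef(\XX')$ has a unique supporting form $\lambda$, up to positive multiples. Since $M$ is interior to $\Pi$, we have $\lambda(N_i)<0$ for at least one $i$.

For each such $i$, the class $tM-N_i$ is ample for large $t$. Proposition~\ref{prop:length} gives a curve $\ell$ with $M\cdot\ell=0$ and $N_i\cdot\ell\ge-\kappa c$. Intersection with $\ell$ is a positive multiple of $\lambda$. Hence $\lambda$ can be normalized to be integral and primitive, and then $\lambda(N_i)\ge-\kappa c$ for all $i$. Thus $\lambda\in\mathcal L$. This is absurd, as $\lambda$ vanishes at an interior point of $\Pi'$. \qed

\subsection{Limits of nef classes}
The following proposition is the central step.

\begin{proposition}\label{prop:limit}
Let $\XX_1,\XX_2,\dots$ be models, and let $B_j\in\Pi\cap\Nef(\XX_j)$ converge to $B$. Then $B$ is a non-negative combination of finitely many classes in $\Lambda\cap\Pi$ that belong to $\Nef(\XX_j)$ for all large $j$.
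\end{proposition}

\begin{proof}
Put $f_v:=\sigma_v(\,\cdot\,;\XX)/A(v)$ and $f_{v,j}:=\sigma_v(\,\cdot\,;\XX_j)/A(v)$. Near $B$, the cone $\Pi$ coincides with $B+T$, where $T$ is its tangent cone at $B$. The functions $f_v$ are convex, non-negative and uniformly bounded near $B$ in $\Pi$. Hence there is a constant $C$, independent of $v$, such that
\begin{equation}\label{eq:upper}
f_v(B+z)\le f_v(B)+C|z|\qquad\text{for all small }z\in T.
\end{equation}
By Proposition~\ref{prop:semicont}, there is a sequence $\varepsilon_j\to0$, independent of $v$, such that
\begin{equation}\label{eq:lower}
f_v(B_j)\ge f_v(B)-\varepsilon_j.
\end{equation}

Let $\Phi$ be the smallest face of $\Pi$ containing $B$, and let $w$ be a small vector in its linear span. Then $\pm w\in T$. For large $j$, the two points
\[
B'=B+w,\qquad B''=2B_j-B'=B-w+2(B_j-B)
\]
lie in $\Pi$ and have midpoint $B_j$. The function $f_{v,j}$ is non-negative, vanishes at $B_j$, and differs from $f_v$ by a linear form (Lemma~\ref{lem:linear}). Therefore
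\begin{align*}
f_{v,j}(B')&\le f_{v,j}(B')+f_{v,j}(B'')-2f_{v,j}(B_j)\\
&=f_v(B')+f_v(B'')-2f_v(B_j)\\
&\le 2C|w|+2C|B_j-B|+2\varepsilon_j,
\end{align*}
by \eqref{eq:upper} and \eqref{eq:lower}. Taking the supremum over $v$, we obtain
\begin{equation}\label{eq:gap}
\limsup_{j\to\infty}\,s(B+w;\XX_j)\le2C|w|.
\end{equation}

Let $\eta>0$ be small, with $2C\eta<1/\kappa$. By Diophantine approximation \cite[Lemma~3.7.7]{BCHM}, $B$ is a convex combination of finitely many points $B+w_i\in\Phi$ for which there are positive integers $k_i$ with
\[
N_i:=k_i(B+w_i)\in\Lambda,\qquad k_i|w_i|\le\eta.
\]
By \eqref{eq:gap}, we have $s(N_i;\XX_j)<1/\kappa$ for large $j$. Corollary~\ref{cor:nef}(1) shows that $N_i\in\Nef(\XX_j)$.
\end{proof}

\subsection{Finiteness of chambers}
We prove Theorem~\ref{thm:chambers}(2). Suppose that $\XX_1,\XX_2,\dots$ are distinct models whose chambers meet $\Pi$. Let $k\ge0$ be the largest integer for which there are linearly independent classes $N_1,\dots,N_k\in\Lambda\cap\Pi$ that are simultaneously nef on infinitely many $\XX_j$. Passing to a subsequence, we assume that they are nef on all $\XX_j$. Let $W$ be their span, and put $N:=N_1+\dots+N_k$. If $W=\Lambda_\R$, then $N$ lies in every chamber $\Amp(\XX_j)$, which contradicts Lemma~\ref{lem:models}. Hence $W\ne\Lambda_\R$.

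The cone $\Pi\cap\Amp(\XX_j)$ has non-empty interior. So it contains a class $L_j$ whose image in $\Lambda_\R/W$ has norm $1$. Since $\Pi$ is polyhedral, there is a bounded sequence $B_j\in\Pi$ with $B_j-L_j\in W$. For each $j$ and large $t$, the class $B_j+tN-L_j$ is a non-negative combination of $N_1,\dots,N_k$. Hence
\begin{equation}\label{eq:tj}
B_j+t_jN\in\Nef(\XX_j)\qquad\text{for some }t_j\ge0.
\end{equation}

We show that $t_j$ can be chosen independently of $j$. For a valuation $v$, write $\sigma_v(\,\cdot\,;\XX_j)=\sigma_v(\,\cdot\,;\XX_1)+\lambda$ as in Lemma~\ref{lem:linear}. Since $N$ is nef on both models, $\lambda(N)=0$. Evaluating at the class \eqref{eq:tj}, we get
\[
\lambda(B_j)=-\sigma_v(B_j+t_jN;\XX_1)\le0.
\]
Therefore $s(B_j;\XX_j)\le s(B_j;\XX_1)$. The right-hand side is bounded by a constant $c>0$. By Corollary~\ref{cor:nef}(2),
\[
B_j+\kappa cN\in\Pi\cap\Nef(\XX_j).
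\]

A subsequence of these classes converges to a class outside $W$. By Proposition~\ref{prop:limit}, some class in $(\Lambda\cap\Pi)\setminus W$ is nef on infinitely many $\XX_j$. This contradicts the maximality of $k$. \qed

\subsection{Fundamental domains}
We use the following results of Looijenga \cite[Theorem~3.8, Proposition~4.1, Application~4.14 and Corollary~4.15]{Loo}. Let $\Gamma$ be a group of automorphisms of a lattice that preserves an open convex cone $C$ containing no line. Then $\Gamma$ has a rational polyhedral fundamental domain on $C^+$ if and only if $C\subset\Gamma\cdot\Pi$ for some rational polyhedral cone $\Pi\subset C^+$. In that case $\Gamma$ is finitely presented. Moreover, the orbit of a lattice point of $C$ meets any rational polyhedral cone in $C^+$ in a finite set.

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Let $\Pi$ be a rational polyhedral fundamental domain for $\Gamma:=\aut(Y,\Delta_Y)$. Every translate of $\Amp(\XX)$ by $\Gamma$ is a chamber. By Lemma~\ref{lem:models}, the stabilizer of $\Amp(\XX)$ is $\Gamma_0:=\aut(\XX,\Delta)$. By Theorem~\ref{thm:chambers}(2), only finitely many translates $g_1\Amp(\XX),\dots,g_h\Amp(\XX)$ meet $\Pi$. By Theorem~\ref{thm:chambers}(1), the cone
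\[
\Pi_0:=\sum_{i=1}^h\bigl(g_i^{-1}\Pi\cap\Nef(\XX)\bigr)
\]
is rational polyhedral.

Let $L\in\Amp(\XX)$. Since $\Amp(\XX)\subset\Amp(Y)$, there is $g\in\Gamma$ with $gL\in\Pi$. Then $g\Amp(\XX)=g_i\Amp(\XX)$ for some $i$. The element $g_i^{-1}g$ lies in $\Gamma_0$ and maps $L$ into $\Pi_0$. This proves (1).

If $\rho(X)=\rho(Y)$, then $\Amp(\XX)=\Amp(X)$ and $\Gamma_0\subset\aut(X,\Delta_X)$. So the translates of $\Pi_0$ by $\aut(X,\Delta_X)$ cover $\Amp(X)$, and the cone conjecture holds. The orbit of an integral ample class under $\aut(X,\Delta_X)$ meets $\Pi_0$ in a finite set, and hence consists of finitely many $\Gamma_0$-orbits. Its stabilizer is finite, so $\Gamma_0$ has finite index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
The lattice $N^1$, its cones and the group $\aut$ do not change under extensions of algebraically closed fields. After a base change, we may therefore assume that the base is the spectrum of a complete discrete valuation ring, with geometric generic fiber $Y$ and geometric special fiber $X$. The groups $N^1(Y)$ and $\aut(Y)$ are finitely generated. After a finite extension of $K$, generators of both are defined over $K$. Now Theorem~\ref{thm:pairs} applies.

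Suppose that Kawamata's form holds for $Y$. A rational nef class on $X$ is nef on $Y$, hence effective on $Y$, and hence effective on $X$. Conversely, an effective nef class on $X$ lies in a cone spanned by finitely many prime divisors. By Theorem~\ref{thm:chambers}(1), applied to the constant family with fiber $X$ over a power series ring, it lies in $\Amp(X)^+$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:models} and~\ref{cor:movable}]
In Corollary~\ref{cor:models}, let $\Pi$ be a fundamental domain for $\aut(Y)$. Given a smooth projective $R$-scheme with generic fiber $Y$, we can change the identification with $Y$ by an automorphism so that its chamber meets $\Pi$. Theorem~\ref{thm:chambers}(2) leaves finitely many possibilities.

For Corollary~\ref{cor:movable}, regard the varieties $X'$ as constant families over a power series ring. The same argument, with $\Bir(X)$ in place of $\Aut(Y)$, shows that they are finite in number. The stabilizer in $\Bir(X)$ of the chamber of $X'$ is $\Aut(X')$. So the proof of Theorem~\ref{thm:pairs}(1), with $\Gamma$ the image of $\Bir(X)$, gives the cone conjecture for $X'$.
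\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Unconditional cases}
Combining Theorem~\ref{thm:smooth} with results in characteristic $0$, we obtain the following.

\begin{corollary}\label{cor:examples}
Let $X$ be a smooth projective specialization, in any characteristic, of a variety $Y$ in characteristic $0$. Then $X$ satisfies the cone conjecture, and $\aut(X)$ is finitely presented, in each of the following cases.
\begin{enumerate}[{\rm(1)}]
\item $Y$ is an Enriques surface, or an Enriques manifold of any dimension.
\item $Y$ is a general Schoen threefold.
\item $Y$ is a smooth anticanonical divisor in a Fano manifold of dimension at least~$4$.
\item $Y$ is a hyperk\"ahler manifold with $b_2(Y)\ge6$, and $\rho(X)=\rho(Y)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The conjecture holds for $Y$ by \cite{Nam,PS,Gac} in case (1), by \cite{GM} in case (2), by \cite{Kol91} in case (3), and by \cite{AV} in case (4). In the first three cases $H^2(Y,\OO_Y)=0$, so that $\rho(X)=\rho(Y)$.
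\end{proof}

In case (1), the characteristic may divide the order of $\pi_1(Y)$. In cases (2) and (3), the special fiber need not retain the fiber product structure or the ambient Fano manifold. Every Enriques surface lifts to characteristic $0$ \cite{Lie}, so case (1) contains the theorem of \cite{BMS} over algebraically closed fields.

\subsection{The volume of the fundamental domain}
Let $Y$ be as in Corollary~\ref{cor:models}. Let $\XX_1,\dots,\XX_h$ be its smooth projective models up to isomorphism, and suppose that their geometric special fibers $X_i$ have Picard number $\rho(Y)$. Fix a Lebesgue measure on $\Lambda_\R$. For $Z=Y$ or $Z=X_i$, let $\vol(\Nef_Z/\aut(Z))\in(0,\infty]$ be the measure of the set of classes $L$ with $L^n\le1$ in a fundamental domain. For Enriques surfaces this is a constant multiple of the volume studied in \cite{BS}.

By Lemma~\ref{lem:models}, the map
\[
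\coprod_{i=1}^h\Amp(\XX_i)/\aut(\XX_i)\longrightarrow\Amp(Y)/\aut(Y)
\]
is injective. Hence
\[
\sum_{i=1}^h\,[\aut(X_i):\aut(\XX_i)]\cdot\vol(\Nef_{X_i}/\aut(X_i))\ \le\ \vol(\Nef_Y/\aut(Y)),
\]
with equality if the chambers of these models fill $\Amp(Y)$ up to measure zero. By Corollary~\ref{cor:models} and Theorem~\ref{thm:pairs}, the number of terms and all the indices are finite. In particular, the volume does not increase under specialization. For the Enriques surfaces considered there, \cite{BS} gives the exact ratio.

\end{document}
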